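\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\def\R{{\bf R}}
\def\Z{{\bf Z}}
\def\N{{\bf N}}
\def\Q{{\bf Q}}
\def\F{{\bf F}}
\def\Sg{\Sigma}
\def\T{{\cal T}}
\def\C{{\cal C}}
\def\M{{\cal M}}
\def\SH{{\rm SH}}
\def\per{{\rm per}}
\def\rank{{\rm rank}\,}
\def\hb{\hfill\vrule height0.18cm width0.14cm}

\title{Resonance in mean square and growth of closed characteristics\\
on compact star-shaped hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
{\it When a compact star-shaped hypersurface in $\R^{2n}$ carries infinitely many
closed characteristics, how sparse can their periods be? We prove that on every
non-degenerate such hypersurface the reciprocals of the prime periods then have a
divergent sum. No convexity or index condition is assumed. The proof rests on a mean
square version of the resonance identity, in which orbits of even and of odd index are
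counted separately. It also shows that a non-degenerate star-shaped hypersurface has
finitely many closed characteristics if and only if its filtered symplectic homology has
bounded dimension. This answers a question of \c{C}ineli, Ginzburg and G\"urel for these
hypersurfaces and confirms their conjecture on the case of dimension one.}
\end{abstract}

\section{Introduction and main results}

Let $\Sg$ be the $C^\infty$ boundary of a compact domain $W\subset\R^{2n}$, $n\ge2$,
which is strictly star-shaped with respect to the origin. Let $J$ be the standard complex
structure, and let $N_\Sg(y)$ be the normal vector at $y\in\Sg$ with $N_\Sg(y)\cdot y=1$.
A {\it closed characteristic} on $\Sg$ is a solution $(\tau,y)$, $\tau>0$, of
\begin{equation}\label{1.1}
\dot y=2JN_\Sg(y),\qquad y(\tau)=y(0),
\end{equation}
taken up to time shift. The factor $2$ makes the period equal to the action. We call
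$(\tau,y)$ {\it prime} if $\tau$ is the minimal period, and write $y^m=(m\tau,y)$ for the
iterates. The hypersurface is {\it non-degenerate} if $1$ is a Floquet multiplier of
algebraic multiplicity exactly $2$ for every closed characteristic, iterates included.
In that case only finitely many periods lie below any given bound. We list the prime
closed characteristics as $\T(\Sg)=\{(\tau_j,y_j)\}_j$ and put
$$
{\cal N}(T)={}^\#\{j\,|\,\tau_j\le T\},\qquad S(\Sg)=\sum_j\frac1{\tau_j}.
$$

The problem studied here is how slowly ${\cal N}(T)$ can grow when $\T(\Sg)$ is infinite.

The set $\T(\Sg)$ is non-empty by the theorem \cite{Rab} of P. Rabinowitz of 1978, and
C. Viterbo showed in \cite{Vit1} of 1989 that it is generically infinite. In 1993
N. Hingston \cite{Hin} proved that the closed geodesics of a Riemannian two-sphere grow at
least as fast as the prime numbers. For convex hypersurfaces in $\R^4$, the surfaces of
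section of H. Hofer, K. Wysocki and E. Zehnder \cite{HWZ} turn our problem into one about
area preserving maps. In higher dimensions, R. Fernandes and J. Pering \cite{FeP} recently
obtained the prime number rate for fiberwise star-shaped hypersurfaces in cotangent
bundles, under a topological condition on the base. In $\R^{2n}$ topology alone forces no
growth, as the irrational ellipsoids show. For $n\ge3$ we know of no lower bound valid
whenever $\T(\Sg)$ is infinite, even for convex $\Sg$. Our main result gives one.

\medskip
{\bf Theorem 1.1.} {\it Let $\Sg\subset\R^{2n}$ be a non-degenerate compact star-shaped
hypersurface. Then either $\T(\Sg)$ is finite or
\begin{equation}\label{1.2}
\sum_j\frac1{\tau_j}=+\infty .
\end{equation}
In the second case $\limsup_{T\to\infty}{\cal N}(T)(\log T)^{1+\delta}/T=+\infty$ for
every $\delta>0$.}
\medskip

The proof develops the resonance identity. Let $i(\cdot)$ be the Conley--Zehnder index,
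equal to $n+1$ for the shortest orbit of an irrational ellipsoid, and let
$\hat i(\cdot)$ be the mean index. We call $y_j$ {\it alternating} if $i(y_j^2)-i(y_j)$
is odd. The even iterates of alternating orbits are {\it bad}, and all other iterates are
{\it good}. The average Euler characteristic $\hat\chi(y_j)$ is $(-1)^{i(y_j)-n-1}$,
divided by $2$ if $y_j$ is alternating. When $\T(\Sg)$ is finite, one has
\begin{equation}\label{1.3}
\sum_{\hat i(y_j)>0}\frac{\hat\chi(y_j)}{\hat i(y_j)}=\frac12 .
\end{equation}
A relation of this kind was discovered by I. Ekeland \cite{Eke} and made explicit by
Viterbo \cite{Vit1}. W. Wang, X. Hu and Y. Long \cite{WHL} proved it for convex
hypersurfaces without any non-degeneracy assumption, and used it to find three closed
characteristics in $\R^6$. For the degenerate star-shaped case see \cite{LLW}.

Our starting point is the argument of \cite{WHL}. There the iterates are counted with
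their Euler characteristics, and the mean slope of this count is compared with the
homology of the loop space. A mean slope cannot exclude an infinite convergent series,
and a signed count misses two orbits of opposite parity. We therefore estimate the
fluctuation of the count around its mean, and we do so for each parity separately.

Let $n_j(t)$ be the number of good iterates of $y_j$ with period at most $t$. Then
\begin{equation}\label{1.4}
n_j(t)=\omega_jt+c_j+g_j(t),\qquad \omega_j=|\hat\chi(y_j)|/\tau_j,
\end{equation}
where $c_j$ is a constant and $g_j$ is a sawtooth function of period $1/\omega_j$ and
mean zero. Call $j$ and $k$ equivalent if $\tau_j/\tau_k\in\Q$ and
$i(y_j)\equiv i(y_k)$ mod $2$. The equivalence classes are the {\it resonance classes},
and each has a {\it parity} $\epsilon\in\{0,1\}$. For a finite class $\C$ put
$g_\C=\sum_{j\in\C}g_j$, and write $\M(f)=\lim_{T\to\infty}\frac1T\int_0^Tf\,dt$.
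Fix $R$ such that $W$ lies in the open ball of radius $R$, a number $C>\pi R^2$, and a
number $\Lambda$ with $|\hat i(y_j)|\le\Lambda\tau_j$ for all $j$. Set
$c=n+1+C\Lambda$. Finally, $\SH^t(W;\F)$ denotes the symplectic homology of $W$ with
action less than $t$ and coefficients in the field $\F$.

\medskip
{\bf Theorem 1.2.} {\it Let $\Sg$ be non-degenerate with $S(\Sg)<+\infty$, and let $B$
be the supremum of $\dim\SH^t(W;\F)$ over all $t$ and $\F$. Then $B\le2CS(\Sg)$, every
resonance class has at most $B$ elements, and for $\epsilon=0,1$ we have
\begin{equation}\label{1.5}
\sum_{\C\ {\rm of\ parity}\ \epsilon}\M(g_\C^2)\le\frac23B^2c^2 .
\end{equation}}

Each term of (\ref{1.5}) is at least $1/12$, however long the periods in $\C$ are.
This is why Theorem 1.1 follows.

In \cite{CGG1}, E. \c{C}ineli, V. Ginzburg and B. G\"urel proved that a dynamically convex
$\Sg$ carries at least $n$ prime closed characteristics. Their key step is that
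$\dim\SH^t(W;\F)=1$ for all $t>0$ if such a $\Sg$ has finitely many. In Theorem C of
\cite{CGG2} they showed, without dynamical convexity, that finiteness of $\T(\Sg)$ makes
this dimension bounded, and they asked about the converse. They left the converse open even
for non-degenerate $\Sg$ with dimension identically one, where they conjectured it in
\cite{CGG1} and \cite{CGG2}. In that case Theorem D of \cite{CGG2} bounds the number of
non-alternating orbits but not that of the alternating ones. We prove the converse for
every bound on the dimension.

\medskip
{\bf Theorem 1.3.} {\it For a non-degenerate compact star-shaped hypersurface $\Sg$ the
following are equivalent.

(i) $\T(\Sg)$ is finite.

(ii) $\dim\SH^t(W;\F_p)$ is bounded in $t$ for some prime $p$.

(iii) $\dim\SH^t(W;\F)$ is bounded uniformly in $t$ and $\F$.

\noindent If $B$ is the supremum in (iii), then ${}^\#\T(\Sg)\le16B^3c^2$.}
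\medskip

The separation of parities also splits (\ref{1.3}) into independent identities.

\medskip
{\bf Theorem 1.4.} {\it Let $\Sg$ be non-degenerate with $\T(\Sg)$ finite. Let
$\rho\in\R$ and $\epsilon\in\{0,1\}$ be such that the set $G$ of all $j$ with
$\hat i(y_j)=\rho\tau_j$ and $i(y_j)\equiv\epsilon$ mod $2$ is non-empty. Then $\rho>0$
and
$$
\sum_{j\in G}\frac{|\hat\chi(y_j)|}{\hat i(y_j)}\in\frac12\N .
$$}

{\bf Remark 1.5.} The exclusion of $\rho<0$ is Theorem B of \cite{CGG2}. Theorem 1.1
gives growth along a sequence of values of $T$. It does not give Hingston's rate for all
large $T$, and degenerate hypersurfaces are not treated here.

\medskip
The paper is organized in the following way.

$\langle1\rangle$ Section 2 states the known results that we use. The main ones are a
uniform bound on the lifetime of homology classes and the localization theorem of
P. Seidel \cite{Sei} and E. Shelukhin and J. Zhao \cite{ShZ}.

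$\langle2\rangle$ Section 3 studies the rescalings $p^kI$ of an interval $I$ on which
$\dim\SH^t(W;\F_p)$ is maximal. There every good orbit of multiplicity prime to $p$
raises the degree of exactly one homology class by $2$.

$\langle3\rangle$ Section 4 shows that the dimension is bounded exactly when
$S(\Sg)<+\infty$.

$\langle4\rangle$ Section 5 proves Theorem 1.2. By Section 3, the number of orbits of one
parity is read off from the degrees of boundedly many classes. The mean index estimate
keeps these degrees near linear functions of the action, so the count has bounded second
differences. Different resonance classes fluctuate orthogonally, and (\ref{1.5}) results.

$\langle5\rangle$ Section 6 derives Theorems 1.1, 1.3 and 1.4.

\medskip
Playing the Smith inequality against a bound on lifetimes is the method of Shelukhin's
proof \cite{She} of the Hofer--Zehnder conjecture. Its use on long intervals of action
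for Reeb flows comes from \cite{CGG1} and \cite{CGG2}. Mean square computations with
sawtooth functions are classical, cf.\ \cite{Fra}. What we add is the exact count of
Section 3 and its use in the estimate (\ref{1.5}).

We write $\N$ for the positive integers and $\F_p$ for the field with $p$ elements.
From now on $\Sg$ is non-degenerate and $S=S(\Sg)$.

\section{A homological structure for closed characteristics}

\subsection{Indices and filtered homology}

For $x=y_j^m$ we call $A(x)=m\tau_j$ the action and $m$ the multiplicity of $x$. Put
$\rho_j=\hat i(y_j)/\tau_j$. The index iteration theory (cf.\ \cite{Lon}) gives
\begin{equation}\label{2.1}
|i(y_j^m)-\rho_j\,m\tau_j|\le n,\qquad |\rho_j|\le\Lambda ,
\end{equation}
and $i(y_j^m)-i(y_j)$ is odd exactly when $y_j^m$ is bad. The constant $\Lambda$ exists
because the linearized equations along all orbits have uniformly bounded coefficients.

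The set $\per(\Sg)$ of all actions is closed and discrete, and it is preserved by
multiplication by positive integers. The parameter $t$ in $\SH^t$ is always positive and
outside $\per(\Sg)$. For $\tau\in\per(\Sg)$, the symbols $\tau-$ and $\tau+$ denote such
parameters just below and just above $\tau$.

\medskip
{\bf Proposition 2.1.} (\cite{CFHW}, \cite{BoO}, \cite{Vit2}; see Section 2 of
\cite{CGG1}) {\it For each field $\F$, the graded spaces $\SH^t=\SH^t(W;\F)$ are finite
dimensional and are the homology of complexes defined over $\Z$. The continuation map
$\SH^s\to\SH^t$ is an isomorphism if $[s,t]$ does not meet $\per(\Sg)$. For small $t$,
$\SH^t$ is one dimensional and lies in degree $n$. For $\tau\in\per(\Sg)$ there is an exact
sequence
\begin{equation}\label{2.2}
\cdots\to\SH_q^{\tau-}\to\SH_q^{\tau+}\to\bigoplus_{A(x)=\tau}L_q(x)
\stackrel{\partial}{\longrightarrow}\SH_{q-1}^{\tau-}\to\cdots .
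\end{equation}
If $x$ is good or ${\rm char}\,\F=2$, the critical module $L(x)$ has a basis
$\check x,\hat x$ of degrees $i(x)$ and $i(x)+1$. Otherwise $L(x)=0$.}
\medskip

We call $x$ {\it visible} if $L(x)\ne0$, and write $\partial_x$ for the restriction of
$\partial$ to $L(x)$.

\medskip
{\bf Proposition 2.2.} (cf.\ \cite{GiS}, \cite{CGG1}) {\it For every field, the
continuation map $\SH^s\to\SH^t$ vanishes when $t-s>\pi R^2$.}
\medskip

We recall why the constant does not depend on the field. The continuation map is the
product with the image of the unit at action $t-s$. For the ball of radius $R$ this image
is zero over $\Z$ beyond the action $\pi R^2$, and the transfer map of \cite{Vit2} from the
ball to $W$ preserves units.

Filter $\SH^t$ by the images of the spaces $\SH^s$, $s<t$. By (\ref{2.2}) the successive
quotients are subquotients of sums of critical modules. Hence Proposition 2.2 gives
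\begin{equation}\label{2.3}
\dim\SH^t_q\le\sum_{t-C<A(x)<t}\dim L_q(x),\qquad t>C .
\end{equation}
Together with (\ref{2.1}), this shows that for $t>C$
\begin{equation}\label{2.4}
\SH_q^t\ne0\ \Longrightarrow\ |q-\rho_jt|\le c\ \mbox{ for some $j$ with an iterate of
action in }(t-C,t).
\end{equation}
In the same way, $|q|\le\Lambda t+n+1$ whenever $\SH^t_q\neq0$, for every $t$.

\subsection{Localization}

Let $p$ be a prime, $\F=\F_p$, and let $u$ be a variable of degree $-2$. The rank of an
$\F_p[u]$-module or homomorphism is taken over the field of fractions. We need the
following form of the theorem of Seidel \cite{Sei} for $p=2$ and of Shelukhin and Zhao
\cite{ShZ} for all $p$.

\medskip
{\bf Proposition 2.3.} {\it There are finitely generated graded $\F_p[u]$-modules $E^t$
and $E(x)$, and homomorphisms $\delta_x:E(x)\to E^{A(x)-}$ of degree $-1$, with the
following properties.

(i) Each module is the homology of a finitely generated free graded complex over
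$\F_p[u]$. Let $V$ be $\SH^t$ or $L(x)$ accordingly, and let $\overline V$ be the homology of
this complex modulo $u$. Then there is an exact sequence
\begin{equation}\label{2.5}
0\to V_{q+1}\to\overline V_q\to V_q\to0 .
\end{equation}
The map $\delta_x$ comes from a chain map. Its reduction $\overline\partial_x$ respects the
sequences (\ref{2.5}) and induces $\pm\partial_x$ on their outer terms.

(ii) $\rank E^t=2\dim\SH^{t/p}$.

(iii) If $p$ does not divide the multiplicity of $x$, then $\rank E(x)=0$. If $x=z^p$,
then $\rank E(x)=2\dim L(z)$ and $\rank\delta_x=2\,\rank\partial_z$.}
\medskip

Here is how this is read from the cited papers, whose grading is opposite to ours. Let $H$
be a convex radial Hamiltonian for $W$ of large slope. The non-constant $1$-periodic orbits
of $pH$ correspond to closed characteristics, and their Hamiltonian action increases with
the period. The module $E^t$ is the $\Z/p$-equivariant Floer homology of $pH$ in the action
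window corresponding to periods below $t$. To define $E(x)$, add to $H$ a small autonomous
function which is constant near $x$ and moves $x$ below the other orbits of the same
period. Then $E(x)$ belongs to the window containing $x$ alone, and $\delta_x$ is the
connecting map of that window.

Modulo $u$, the equivariant complex is the cone of $1-\sigma$, where $\sigma$ is the
rotation of loops by $1/p$. As $H$ is autonomous, $\sigma$ is the identity on homology
(cf.\ \cite{PoS}), which gives (i). The equivariant pair-of-pants product is a filtered
chain map. After $u$ is inverted, it identifies the equivariant homology of $pH$ in a window
$pI$ with the homology of $H$ in $I$, tensored with a free module of rank two. This
identification is natural in $I$, which gives (ii) and (iii). In the first case of (iii)
the window of $H$ contains no orbit.

\medskip
{\bf Lemma 2.4.} {\it Over $\F_p$ we have $\dim\SH^t\ge\dim\SH^{t/p}$, with equality if
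and only if $E^t$ is free. If $x=z^p$ is visible, then so is $z$, and $E(x)$ is free.}

{\bf Proof.} Let $E$ be one of the modules, and suppose that it has $k$ cyclic torsion
summands. The universal coefficient theorem and (\ref{2.5}) give
$2\dim V=\dim\overline V=\rank E+2k$. Now (ii) of Proposition 2.3 yields the first
assertion. If $p=2$, every orbit is visible. If $p$ is odd, $z^p$ is good exactly when $z$
is good. So $\dim L(x)=\dim L(z)=2$, and (iii) yields the second assertion. \hb

\section{Critical modules on intervals of maximal dimension}

In this section $\F=\F_p$, and we assume that
$$
B_p=\sup_t\dim\SH^t(W;\F_p)<+\infty .
$$
Let $P^t(X)=\sum_q\dim\SH_q^t\,X^q$ be the Poincar\'e polynomial.

\medskip
{\bf Definition 3.1.} {\it An interval $I=(\alpha,\beta)$ with $0<\alpha<\beta<\infty$ is
maximal for $p$ if it does not meet $\per(\Sg)$ and $\dim\SH^t=B_p$ for $t\in I$.}
\medskip

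Maximal intervals exist, and a subinterval of one is again maximal.

\medskip
{\bf Proposition 3.2.} {\it Let $I$ be maximal for $p$, let $k\ge1$, and let
$\tau\in\per(\Sg)\cap p^kI$. Then
\begin{equation}\label{3.1}
P^{\tau+}(X)-P^{\tau-}(X)=\sum_{A(x)=\tau}e(x)\left(X^{i(x)+1}-X^{i(x)-1}\right),
\end{equation}
where $e(x)\in\{0,1\}$. We have $e(x)=0$ if $x$ is not visible, and $e(x)=1$ if $x$ is
good and its multiplicity is prime to $p$.}

{\bf Proof.} If $t\notin\per(\Sg)$, then $t/p\notin\per(\Sg)$. So Lemma 2.4 and the
definition of $B_p$ show by induction that $\dim\SH^t=B_p$ on every $p^kI$, $k\ge0$.
By the same lemma, $E^t$ is free for $t\in p^kI$, $k\ge1$.

{\bf Claim.} {\it If $x$ is visible and $\tau=A(x)\in p^kI$ with $k\ge1$, then
$\ker\partial_x\ne0$. If moreover the multiplicity of $x$ is prime to $p$, then
$\partial_x\hat x=0$.}

Suppose first that the multiplicity is prime to $p$. Multiplication by $u$ gives the exact
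sequence
$$
E_{q+2}(x)\stackrel{u}{\longrightarrow}E_q(x)\to\overline{L(x)}_q\to E_{q+1}(x).
$$
By (\ref{2.5}), $\overline{L(x)}_q=0$ for $q>i(x)+1$. Since $E(x)$ vanishes in high degrees,
it follows that $E_q(x)=0$ for $q>i(x)+1$. Hence $\hat x$ is the image of some
$\xi\in E_{i(x)+1}(x)$. By (iii) of Proposition 2.3, $\xi$ is a torsion element. As
$E^{\tau-}$ is free, $\delta_x\xi=0$, and therefore $\partial_x\hat x=0$.

For the remaining orbits we use induction on $k$. Let $x=z^p$. Then
$A(z)\in\per(\Sg)\cap p^{k-1}I$, which forces $k\ge2$. The orbit $z$ is visible, so
$\rank\partial_z\le1$ by the induction hypothesis. Thus $\delta_x$ has rank at most $2$ on
the free module $E(x)$ of rank $4$, and it has a non-zero homogeneous element in its kernel.
Because $E^{\tau-}$ is free, we may divide this element by $u$ as often as possible and stay
in the kernel. We obtain $\xi\in\ker\delta_x$ with $\xi\notin uE(x)$. Its image in
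$\overline{L(x)}$ is non-zero and is killed by $\overline\partial_x$. If $\partial_x$ were
injective, (\ref{2.5}) would make $\overline\partial_x$ injective as well. So
$\ker\partial_x\ne0$, and the claim is proved.

Now let $r$ be the number of visible orbits of action $\tau$. The domain of $\partial$ in
(\ref{2.2}) has dimension $2r$, and
$$
0=\dim\SH^{\tau+}-\dim\SH^{\tau-}=\dim\ker\partial-\rank\partial=2\dim\ker\partial-2r .
$$
By the claim, $\ker\partial$ is therefore the direct sum of the spaces $\ker\partial_x$, and
each of these is a graded line when $x$ is visible. There are two possibilities.

If $\ker\partial_x$ is spanned by $\hat x$, then $x$ adds a class of degree $i(x)+1$ and
removes one of degree $i(x)-1$. We put $e(x)=1$.

If $\ker\partial_x$ is spanned by $\check x$, then $x$ adds a class of degree $i(x)$ and
removes one of the same degree. We put $e(x)=0$.

Summing over $x$ gives (\ref{3.1}). By the claim, the second possibility requires $p$ to
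divide the multiplicity. \hb

\section{Dimension bounds and reciprocal periods}

For any set $K$ of indices and $0<a<b$ we have the elementary estimate
\begin{equation}\label{4.1}
{}^\#\{(j,m)\,|\,j\in K,\ a<m\tau_j\le b\}\le(b-a)\sum_{j\in K}\frac1{\tau_j}+{\cal N}(b).
\end{equation}
If $S<+\infty$, then ${\cal N}(T)=o(T)$. Indeed, for every $T_0$ we have
${\cal N}(T)/T\le{\cal N}(T_0)/T+\sum_{\tau_j>T_0}1/\tau_j$.

\medskip
{\bf Lemma 4.1.} {\it If $S<+\infty$, then $\dim\SH^t(W;\F)\le2CS$ for all $t$ and $\F$.}

{\bf Proof.} By the universal coefficient theorem it suffices to treat $\F=\F_p$. Let $t_0$
lie in an interval $(\alpha,\beta)$, $\alpha>0$, which does not meet $\per(\Sg)$. Let
$\ell=p^k$ be large. For almost every $t\in(\alpha\ell,\beta\ell)$, Lemma 2.4 and
(\ref{2.3}) give
$$
\dim\SH^{t_0}\le\dim\SH^t\le2\,{}^\#\{x\,|\,t-C<A(x)<t\}.
$$
We integrate over $t$ and use (\ref{4.1}):
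$$
(\beta-\alpha)\ell\,\dim\SH^{t_0}\le
2C\left(((\beta-\alpha)\ell+C)S+{\cal N}(\beta\ell)\right).
$$
Divide by $\ell$ and let $k\to\infty$. \hb

\medskip
{\bf Lemma 4.2.} {\it If $B_2<+\infty$, every resonance class has at most $B_2$ elements.}

{\bf Proof.} Take $r$ elements of one class and a common multiple $\tau$ of their periods.
Over $\F_2$ the direct sum in (\ref{2.2}) has dimension at least $2r$. By exactness this
dimension is at most $\dim\SH^{\tau-}+\dim\SH^{\tau+}\le2B_2$. \hb

\medskip
{\bf Lemma 4.3.} {\it If $B_p<+\infty$ for some prime $p$, then $S<+\infty$.}

{\bf Proof.} Let $I=(\alpha,\beta)$ be maximal for $p$ and let $\ell=p^k$. Put
$D(t)=\sum_qq\dim\SH^t_q(W;\F_p)$. Then $|D(t)|\le B_p(\Lambda t+n+1)$. By Proposition 3.2,
$D$ is non-decreasing on $\ell I$, and each $y_j^m$ with $m$ prime to $2p$ and
$m\tau_j\in\ell I$ contributes $2$ to its increase. Such $m$ have density at least $1/3$
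in $\N$. So for each finite set $K$ of indices, as $k\to\infty$,
$$
\frac23(\beta-\alpha)\ell\sum_{j\in K}\frac1{\tau_j}-O(1)\le2B_p(\Lambda\beta\ell+n+1).
$$
Hence $\sum_{j\in K}1/\tau_j\le3B_p\Lambda\beta/(\beta-\alpha)$, and this bound does not
depend on $K$. \hb

\section{Proof of Theorem 1.2}

Assume $S<+\infty$. Lemmas 4.1 and 4.2 prove the first two assertions of the theorem. In
particular every resonance class is finite, and $g_\C$ is a bounded periodic function of
mean zero.

For $h>0$ and a finite set $K$ of indices, put $n_K=\sum_{j\in K}n_j$ and
\begin{equation}\label{5.1}
\phi_{K,h}(t)=n_K(t+2h)-2n_K(t+h)+n_K(t).
\end{equation}
The linear terms of (\ref{1.4}) cancel here. Thus $\phi_{K,h}$ is the sum of the second
differences of the functions $g_j$, $j\in K$.

\medskip
{\bf Lemma 5.1.} {\it Let $\C\ne\C'$ be resonance classes of the same parity. Then

(i) $\M(g_\C^2)\ge1/12$;

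(ii) $\M(\phi_{\C,h}\,\phi_{\C',h})=0$ for every $h>0$;

(iii) $\lim_{T\to\infty}\frac1T\int_0^T\M(\phi_{\C,h}^2)\,dh=6\,\M(g_\C^2)$.}

{\bf Proof.} As $n_\C$ takes integer values, (\ref{1.4}) gives
$|g_\C(t)|\ge{\rm dist}(\omega t+c',\Z)$, where $\omega=\sum_{j\in\C}\omega_j>0$ and $c'$ is
a constant. The right side has mean square $1/12$. This proves (i).

The functions $\phi_{\C,h}$ and $\phi_{\C',h}$ have mean zero, and they have periods whose
ratio is irrational. So their Fourier series have no frequency in common, and (ii) follows
by approximating both in mean square with partial sums.

Write $g_\C=\sum_{\lambda\ne0}a_\lambda e^{\sqrt{-1}\lambda t}$. By Parseval's identity,
$$
\M(\phi_{\C,h}^2)=\sum_{\lambda\ne0}|a_\lambda|^2\,(6-8\cos\lambda h+2\cos2\lambda h).
$$
The series converges uniformly in $h$, and averaging over $h$ gives (iii). \hb

\medskip
{\bf Proof of (\ref{1.5}).} Fix $\epsilon\in\{0,1\}$, a finite union $K_0$ of classes of
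parity $\epsilon$, and $h>0$. Put
$$
\phi_0=\phi_{K_0,h},\qquad V=\M(\phi_0^2)=\sum_{\C\subset K_0}\M(\phi_{\C,h}^2).
$$
We shall prove
\begin{equation}\label{5.2}
V\le4B^2c^2 .
\end{equation}
Averaging (\ref{5.2}) over $h$ with (iii) of Lemma 5.1, and then letting $K_0$ increase,
gives (\ref{1.5}). The proof of (\ref{5.2}) has three steps.

{\bf Step 1.} {\it Choice of a large finite set of orbits and of a prime.}

Let $\eta>0$. Choose a finite union $K\supset K_0$ of resonance classes, of both parities,
with $\sum_{j\notin K}1/\tau_j\le\eta$. Let $K_1$ be the part of $K$ of parity $\epsilon$,
and put $\phi=\phi_{K_1,h}$. By (ii) of Lemma 5.1,
\begin{equation}\label{5.3}
\M(\phi_0\phi)=V .
\end{equation}
Let $\tau_*$ be the smallest period on $\Sg$. For a class $\C$, the number
$|\phi_{\C,h}(t)|$ is at most the number of iterates of its members with action in
$(t,t+2h]$. This number is at most $B(1+2h/\tau_*)$, and its mean is
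$2h\sum_{j\in\C}1/\tau_j$. Using orthogonality again, we get
\begin{equation}\label{5.4}
\M(\phi^2)\le Q:=2hSB(1+2h/\tau_*).
\end{equation}
The constant $Q$ does not depend on $\eta$ or $K$.

Choose an odd prime $p\ge1/\eta$ and an interval $I=(\alpha,\beta)$ which is maximal for
$p$. We use coefficients in $\F_p$, and we let $\ell=p^k$ with $k\to\infty$. Call
$t\in\ell I$ {\it regular} if

(a) $[t-C,t+2h]\subset\ell I$, and none of $t$, $t+h$, $t+2h$ lies in $\per(\Sg)$;

(b) every closed characteristic with action in $[t-C,t+2h]$ has the form $y_j^m$ with
$j\in K$ and $m$ prime to $p$.

\noindent Apply (\ref{4.1}) to the complement of $K$, and also with all periods multiplied
by $p$. Since ${\cal N}(T)=o(T)$, at most $(\eta+S/p)(\beta-\alpha)\ell+o(\ell)$ orbits with
action in $\ell I$ are not of the form required in (b). Each of them excludes a set of
values of $t$ of length $2h+C$. Hence the proportion of $\ell I$ which is not regular is at
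most
\begin{equation}\label{5.5}
(2h+C)(1+S)\eta+o(1).
\end{equation}

{\bf Step 2.} {\it If $k$ is large and $t\in\ell I$ is regular, then $|\phi(t)|\le2Bc$.}

Let $\rho$ run through the finitely many distinct values $\rho_j$, $j\in K$, and put
$$
U_\rho=\{q\in\Z\,|\,|q-\rho t|\le c+2\Lambda h\}.
$$
Since $t\ge\alpha\ell$, these sets are pairwise disjoint when $k$ is large. Let
$s\in[t,t+2h]\setminus\per(\Sg)$. By (\ref{2.4}) and (b), every degree $q$ with
$\SH_q^s\ne0$ satisfies $|q-\rho s|\le c$ for one of the values $\rho$. It then lies in
$U_\rho$, and so this $\rho$ is unique. Define
$$
b_\rho(s)=\sum_{q\in U_\rho,\ q\not\equiv\epsilon}\dim\SH_q^s,\qquad
D_\epsilon(s)=\sum_{q\not\equiv\epsilon}q\dim\SH_q^s,
$$
with congruences taken modulo $2$. Then
\begin{equation}\label{5.6}
\Big|D_\epsilon(s)-s\sum_\rho\rho\,b_\rho(s)\Big|\le Bc .
\end{equation}

If $x=y_j^m$ has action in $[t,t+2h]$, then by (\ref{2.1}) both $i(x)-1$ and $i(x)+1$ lie in
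$U_{\rho_j}$. These two degrees have the same parity. So (\ref{3.1}) shows that
$b_\rho(s)$ does not depend on $s$. By (\ref{5.6}), $D_\epsilon$ differs from a linear
function by at most $Bc$ on $[t,t+2h]$, and thus
\begin{equation}\label{5.7}
|D_\epsilon(t+2h)-2D_\epsilon(t+h)+D_\epsilon(t)|\le4Bc .
\end{equation}

On the other hand, by (b) and Proposition 3.2, each good orbit $x$ with action in this range
has $e(x)=1$. Each bad one has $e(x)=0$, because $p$ is odd. A good iterate of $y_j$ has the
index parity of $y_j$. It therefore increases $D_\epsilon$ by $2$ if $j\in K_1$, and leaves
it unchanged otherwise. Hence $D_\epsilon-2n_{K_1}$ is constant on $[t,t+2h]$. The left side
of (\ref{5.7}) equals $2|\phi(t)|$, and Step 2 is proved.

{\bf Step 3.} {\it Conclusion.}

As $k\to\infty$, the averages of $\phi_0\phi$, $\phi_0^2$ and $\phi^2$ over $\ell I$ tend to
their means. We split $\ell I$ into its regular and non-regular parts. On the first we use
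Step 2, and on the second we use (\ref{5.4}) and (\ref{5.5}). By (\ref{5.3}) and the
Cauchy--Schwarz inequality,
$$
V\le2Bc\sqrt V+\sup|\phi_0|\,\sqrt{Q(2h+C)(1+S)\eta}\,.
$$
Here $V$, $B$, $c$, $\phi_0$ and $Q$ do not depend on $\eta$. Letting $\eta\to0$ gives
(\ref{5.2}), and Theorem 1.2 is proved. \hb

\section{Proofs of Theorems 1.1, 1.3 and 1.4}

{\bf Proof of Theorem 1.1.} Suppose $S<+\infty$. By (\ref{1.5}) and (i) of Lemma 5.1, there
are at most $8B^2c^2$ resonance classes of each parity. Each has at most $B$ elements, so
\begin{equation}\label{6.1}
{}^\#\T(\Sg)\le16B^3c^2<+\infty .
\end{equation}
This proves the alternative. If ${\cal N}(T)=O(T/(\log T)^{1+\delta})$ for some $\delta>0$,
then
$$
\sum_{2^{k-1}<\tau_j\le2^k}\frac1{\tau_j}=O(k^{-1-\delta}),
$$
and $S<+\infty$. This gives the last assertion. \hb

\medskip
{\bf Proof of Theorem 1.3.} Lemma 4.1 shows that (i) implies (iii), and (iii) clearly
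implies (ii). If (ii) holds, then $S<+\infty$ by Lemma 4.3. Now (\ref{6.1}) gives (i)
together with the stated bound. \hb

\medskip
{\bf Proof of Theorem 1.4.} Put $\Omega=\sum_{j\in G}\omega_j>0$. Let $p$ be an odd prime.
By Lemma 4.1 there is an interval $I=(\alpha,\beta)$ which is maximal for $p$. We shorten it
so that the compact sets $\rho'\overline I$ are pairwise disjoint, where $\rho'$ runs through
the distinct values $\rho_j$. For large $\ell=p^k$, the $c$-neighborhoods of the sets
$\ell\rho'\overline I$ are pairwise disjoint too. Let $U$ be the one belonging to $\rho$.
For $t\in\ell I$ put
$$
b=\sum_{q\in U,\ q\not\equiv\epsilon}\dim\SH_q^t,\qquad
D(t)=\sum_{q\in U,\ q\not\equiv\epsilon}q\dim\SH_q^t .
$$
By (\ref{2.1}) and (\ref{3.1}), the integer $b\in[0,B]$ does not depend on $t\in\ell I$.
Passing to a subsequence, we may assume that it does not depend on $k$ either. By
(\ref{2.4}), $|D(t)-\rho bt|\le Bc$.

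By (\ref{3.1}), the increase of $D$ over $\ell I$ is $2\sum e(x)$, summed over the iterates
$x$ of the orbits $y_j$, $j\in G$, with action in $\ell I$. The number of good ones among
them is $\Omega(\beta-\alpha)\ell+O(1)$. Up to an error $O(1)$, a proportion $1-1/p$ of these
have multiplicity prime to $p$. Letting $k\to\infty$, we obtain
$$
2\Omega\left(1-\frac1p\right)\le\rho b\le2\Omega .
$$
Thus $\rho>0$ and $b\ge1$, and $2\Omega/\rho$ is within $B/(p-1)$ of a positive integer. As
$p$ is arbitrarily large, $2\Omega/\rho\in\N$. Finally,
$\omega_j/\rho=|\hat\chi(y_j)|/\hat i(y_j)$ for $j\in G$, and the theorem follows. \hb

\end{document}
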